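\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CZ}{Calder\'on--Zygmund}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\lie}{\mathfrak}
\newcommand{\dist}{\varrho}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Weak type estimates for heat semigroups on Lie groups]{Weak type $(1,1)$ estimates for heat semigroups on connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be any sub-Laplacian on any connected Lie group $G$. We prove that the heat maximal operator, the imaginary powers of $\Delta$ and the Littlewood--Paley function of the Poisson semigroup are of weak type $(1,1)$. The proof combines a Calder\'on--Zygmund decomposition that needs no doubling with an $L^1$-regularity estimate for the heat kernel $h_t$, valid at all times on all amenable Lie groups. On these groups $\|\nabla h_t\|_1$ is bounded by $t^{-1/2}$ times a power of $\log(2+t)$, and an example shows that the logarithm cannot be omitted.
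\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group, and let $X_1,\dots,X_q$ be left-invariant vector fields that generate its Lie algebra $\lie g$. Lebesgue spaces on $G$ refer to a right Haar measure $\mu$. The sub-Laplacian
\[
\Delta=-\sum_{j=1}^q X_j^2
\]
is essentially self-adjoint on $L^2(G)$, and $e^{-t\Delta}$ is a symmetric diffusion semigroup. We consider the maximal operator and the Littlewood--Paley function
\[
\mathcal Mf=\sup_{t>0}|e^{-t\Delta}f|,\qquad
\mathcal Gf=\Big(\int_0^\infty|t\partial_te^{-t\sqrt\Delta}f|^2\,\frac{\di t}{t}\Big)^{1/2},
\]
and the operators $F(\Delta)$ with $F$ of \emph{Laplace transform type}, that is,
\[
F(\lambda)=\int_0^\infty a(t)\,\lambda e^{-t\lambda}\di t,\qquad a\in L^\infty(0,\infty).
\]
The choice $a(t)=t^{-is}/\Gamma(1-is)$, $s\in\RR$, gives the imaginary power $\Delta^{is}$.

By Stein's general theory \cite{St}, all these operators are bounded on $L^p(G)$ for $1<p<\infty$. That theory does not reach $p=1$; in its discrete-time version the maximal inequality can actually fail there \cite{Or}. Our main result settles the endpoint problem on Lie groups.

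\begin{teo}\label{thm:main}
For every connected Lie group $G$ and every sub-Laplacian $\Delta$ on $G$, the operators $\mathcal M$ and $\mathcal G$, and all operators $F(\Delta)$ with $F$ of Laplace transform type, are of weak type $(1,1)$.
\end{teo}

The problem for $\mathcal M$ was studied by Cowling, Gaudry, Giulini and Mauceri \cite{CGGM}. They treated the supremum over $t<1$ on all Lie groups, and the full operator on groups of polynomial growth and on several classes of Iwasawa $AN$ groups. Further endpoint results for maximal operators or multipliers were obtained for symmetric spaces, and for distinguished Laplacians on Iwasawa $AN$ groups and on Damek--Ricci spaces \cite{An,ADY,AJ,CGHM,HS,Va}. In exponential growth these results depend on spherical analysis. As far as we know, the general case was open, even for solvable groups. Obstacle problems have recently given very general weak type bounds for Riesz transforms (see \cite{Ou} and its references), but that method is tailored to operators of a different kind.

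Our starting point is the proof by Martini, Ottazzi and Vallarino \cite{MOV} of a multiplier theorem for a distinguished sub-Laplacian on $N\rtimes\RR$, where $\RR$ acts by dilations on a stratified group $N$. Following Hebisch and Steger \cite{HS}, they base their \CZ\ argument on integrated kernel estimates. The decisive one is
\begin{equation}\label{eq:MOV}
\|\nabla h_t\|_1\le Ct^{-1/2}\qquad\forall t>0,
\end{equation}
where $h_t$ is the heat kernel and $\nabla=(X_1,\dots,X_q)$. They prove it without spherical analysis, from a formula \cite{Mu,Gn} that expresses $h_t$ as a superposition of dilates of a fixed kernel on the normal subgroup $N$. A large dilate has a small gradient in $L^1$, so the task is to show that large dilates carry most of the mass. Hebisch \cite{He} constructed \CZ\ decompositions on all connected amenable Lie groups, so in that generality the missing ingredient was a substitute for \eqref{eq:MOV}.

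We show that the superposition idea can be carried out on every amenable Lie group, one abelian normal subgroup at a time, with conditioning in place of an explicit formula. Let $|y|$ be the Carnot--Carath\'eodory distance of $y$ from the identity $e_G$.

\begin{teo}\label{thm:heat}
Suppose that $G$ is amenable. Then, for all $t>0$ and $y\ne e_G$,
\begin{align}
\|h_t(\cdot\,y)-h_t\|_1&\le C\,\frac{|y|}{\sqrt t}\,\log^{\dim G}\Big(2+\frac{\sqrt t}{|y|}\Big),\label{eq:modulus}\\
\|\nabla h_t\|_1&\le C\,t^{-1/2}\log^{\dim G}(2+t),\label{eq:gradient}\\
\|\Delta e^{-t\Delta}\|_{1\to1}&\le C\,t^{-1}.\label{eq:analytic}
\end{align}
On the other hand, there is an elliptic $\Delta$ on a four-dimensional solvable group such that $\|\nabla h_t\|_1\ge c\,t^{-1/2}\log t$ for all large $t$.
\end{teo}

Thus \eqref{eq:MOV} is false on amenable groups in general, but fails only by logarithms. We do not know the optimal power of the logarithm. Note also that Theorem \ref{thm:main} cannot be extended to multipliers of finite smoothness, because there are solvable groups on which $L^p$-multipliers must be holomorphic near some point of the spectrum \cite{CM,HLM}.

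Theorem \ref{thm:main} and its proof have the following consequences.

\begin{coro}\label{cor:homogeneous}
The conclusions of Theorem \ref{thm:main} hold for the Laplace--Beltrami operator and the Riemannian measure of every connected homogeneous Riemannian manifold.
\end{coro}

\begin{coro}\label{cor:ergodic}
Suppose that $G$ is amenable and acts measurably on the right on a standard probability space $Y$, preserving the measure. For all $\phi\in L^1(Y)$, the averages $\int_G\phi(yx)\,h_t(x)\di\mu(x)$ converge for almost every $y$, as $t\to\infty$, to the conditional expectation of $\phi$ with respect to the invariant sets.
\end{coro}

In Section \ref{s:groups} we single out, in any simply connected amenable group of exponential growth, an abelian ideal that plays the role of $N$. Part of this ideal may be dilated by no element of the group. This has no counterpart in \cite{MOV} and is the main difficulty.

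In Section \ref{s:CZ} we prove a weak type criterion for Markov semigroups on metric measure spaces. It asks for two integrated estimates of the kernel, at all times, or just at small times if there is a spectral gap.

In Section \ref{s:heat} we establish these estimates on amenable groups by induction on the dimension, and we give the example of Theorem \ref{thm:heat}. The proofs of the results stated above are completed in Section \ref{s:theorem}.

We write $A\lesssim B$ if $A\le CB$ for a constant $C$ that does not depend on the variables at hand, and $A\sim B$ if $A\lesssim B\lesssim A$. The total variation norm of a measure $\alpha$ is $\|\alpha\|$, the unit mass at $x$ is $\delta_x$, and the indicator function of $E$ is $\one_E$.

\section{Amenable Lie groups}\label{s:groups}

In this section we collect the algebraic and metric facts on which the induction rests.

\subsection{Distances and quotients}\label{subs:distance}
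The fields $X_j$ need not be linearly independent. The length $|y|$ is the infimum of $\int_0^1(\sum_ja_j^2)^{1/2}$ over the curves $\gamma:[0,1]\to G$ from $e_G$ to $y$ with $\dot\gamma=\sum_ja_jX_j$. The left-invariant distance $\dist(x,y)=|x^{-1}y|$ induces the topology of $G$, and its closed balls are compact. Integration along such curves gives, for smooth $f$ and $1\le p<\infty$,
\begin{equation}\label{eq:translation}
\|f(\cdot\,y)-f\|_p\le|y|\,\|\nabla f\|_p.
\end{equation}
A quotient $\bar G$ of $G$ by a closed normal subgroup is always equipped with the images of the $X_j$. The length of an element of $\bar G$ is then the minimum of the lengths of its preimages.

If $G$ is simply connected, then its connected normal Lie subgroups are closed and simply connected, and the corresponding quotients are simply connected \cite[\S3.18]{Var}. Recall that $G$ is amenable if and only if the Levi factor of $\lie g$ is compact. This property passes to quotients and to covering groups.

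\subsection{Weights}
Let $G$ be amenable and let $\pi$ be a representation of $G$ on a finite-dimensional real normed space $W$. Integration along curves shows that
\begin{equation}\label{eq:exponential}
\|\pi(x)\|\le e^{C|x|}.
\end{equation}

Suppose that $\pi$ is irreducible. Then $\mathrm d\pi(\lie g)$ is reductive. Its semisimple part is compact, and its centre lies in a copy of $\RR$ or $\CC$ by Schur's lemma. Hence there are a Euclidean norm on $W$ and a continuous homomorphism $\chi:G\to\RR$ such that $\|\pi(x)w\|=e^{\chi(x)}\|w\|$. We call $\chi$ the \emph{weight} of $W$. The weights of an arbitrary representation are those of its composition factors.

If all the weights vanish, then in a suitable basis $\pi$ is block triangular with orthogonal diagonal blocks. Since $x$ is a product of at most $1+|x|$ elements of length at most $1$, in this case
\begin{equation}\label{eq:polynomial}
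\|\pi(x)\|\lesssim(1+|x|)^{\dim W}.
\end{equation}
If all the weights of the adjoint representation vanish, then $G$ is of type (R), and so it has polynomial volume growth \cite{Gu}.

\subsection{An abelian ideal}\label{subs:ideal}
In this subsection $G$ is simply connected, amenable and not of polynomial growth. We write $x\cdot v$ for $\Ad(x)v$.

Among the ideals of $\lie g$ that have a nonzero weight, choose one, $\lie m$, of least dimension $d$. Let $\lie z$ be the sum of all ideals of $\lie g$ properly contained in $\lie m$. By minimality, all the weights of $\lie z$ vanish, so $\lie z\ne\lie m$. Consequently $\lie m/\lie z$ is irreducible, its weight $\chi$ is nonzero, and
\begin{equation}\label{eq:cyclic}
\text{the $G$-orbit of each $w\in\lie m\setminus\lie z$ spans $\lie m$.}
\end{equation}

Fix $a\in G$ with $\chi(a)=1$. Let $\lie g_s$ be the real spectral subspace of $\Ad(a)$ corresponding to the eigenvalues of modulus $e^s$, so that $[\lie g_s,\lie g_{s'}]\subset\lie g_{s+s'}$. Then $\lie m=\lie m_1\oplus\lie z$, where $\lie m_1=\lie m\cap\lie g_1$ and $\lie z=\lie m\cap\lie g_0$. Let $\Pi$ be the projection of $\lie m$ onto $\lie m_1$ along $\lie z$. We fix a Euclidean norm on $\lie m$ for which $\Pi$ is orthogonal and
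\begin{equation}\label{eq:conformal}
\|\Pi(x\cdot w)\|=e^{\chi(x)}\|\Pi w\|\qquad\forall x\in G,\ w\in\lie m.
\end{equation}

The estimate in the next lemma is a case of the well-known exponential distortion of the exponential radical (cf.\ \cite{Os}).

\begin{lem}\label{lem:distortion}
The ideal $\lie m$ is abelian, $\chi$ vanishes on $\exp\lie m$, and
\[
1+|\exp v|\sim\log(3+\|v\|)\qquad\forall v\in\lie m.
\]
\end{lem}
\begin{proof}
We have $[\lie m_1,\lie z]\subset\lie z\cap\lie g_1=0$ and $[\lie m_1,\lie m_1]\subset\lie m\cap\lie g_2=0$. So the centre of $\lie m$, which is an ideal of $\lie g$, contains $\lie m_1$. By \eqref{eq:cyclic} it equals $\lie m$. In particular $\exp\lie m$ acts trivially on $\lie m$, and $\chi$ vanishes on it.

For $v\in\lie m_1$ and $n\in\NN$ we have $\exp v=a^n\exp(a^{-n}\cdot v)\,a^{-n}$ and $\|a^{-n}\cdot v\|=e^{-n}\|v\|$. This gives $|\exp v|\lesssim\log(3+\|v\|)$ on $\lie m_1$. The bound extends to $\lie m$, because finitely many subspaces $x\cdot\lie m_1$ span $\lie m$ and $\exp$ is a homomorphism on $\lie m$.

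Conversely, by Ado's theorem \cite[\S3.17]{Var}, $G$ has a finite-dimensional representation $\pi$ such that $\mathrm d\pi$ is injective and maps the nilradical, hence $\lie m$, to nilpotent matrices. Then $\mathrm d\pi(v)=\log\pi(\exp v)$ is a fixed polynomial in $\pi(\exp v)$, and \eqref{eq:exponential} yields $\|v\|\lesssim e^{C|\exp v|}$.
\end{proof}

Let $\beta$ be the restriction of $\mu$ to $\{|x|\le1\}$, normalized to have mass $1$.

\begin{lem}\label{lem:sublevel}
There exists $\kappa>0$ such that, for all $\ell\in\lie m^*\setminus\{0\}$, $w\in\lie m\setminus\lie z$ and $\varepsilon>0$,
\[
\beta\{x:|\ell(x\cdot w)|\le\varepsilon\,\|\ell\|\,\|\Pi w\|\}\lesssim\varepsilon^\kappa.
\]
\end{lem}
\begin{proof}
The linear span $\mathcal A$ of the operators $\Ad(x)|_{\lie m}$ is an algebra. It contains $\Pi$, which is a polynomial in $\Ad(a)|_{\lie m}$. Hence the functional $A\mapsto\ell(Aw)$ on $\mathcal A$ has norm at least
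\[
\sup\{|\ell(A\Pi w)|:A\in\mathcal A,\ \|A\|\le1\}\gtrsim\|\ell\|\,\|\Pi w\|.
\]
The last inequality follows from \eqref{eq:cyclic} and the compactness of the unit spheres of $\lie m^*$ and $\lie m_1$.

It remains to prove that $\beta\{|f_\phi|\le\varepsilon\}\lesssim\varepsilon^\kappa$ uniformly for $\phi$ in the unit sphere of $\mathcal A^*$, where $f_\phi(x)=\phi(\Ad(x)|_{\lie m})$. This is a standard argument (cf.\ \cite[\S3]{KM}). Each $f_\phi$ is real-analytic and not identically zero. So, given $(\phi,x)$, some directional derivative of $f_\phi$ of some order $k\ge0$, in a chart about $x$, is nonzero at $x$. This derivative stays bounded away from zero in a neighbourhood of $(\phi,x)$. If $k=0$, then for small $\varepsilon$ the sublevel sets do not meet this neighbourhood. If $k\ge1$, they meet it in measure $O(\varepsilon^{1/k})$, by Fubini's theorem and the bound $|\{|f|\le\varepsilon\}|\le C_k\varepsilon^{1/k}$ for real functions with $|f^{(k)}|\ge1$ on an interval. We conclude by compactness.
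\end{proof}

\section{\CZ\ theory}\label{s:CZ}

In this section $(X,\dist)$ is a metric space whose closed balls are compact, and $\mu$ is a Radon measure on $X$. Open balls are denoted by $B(y,r)$.

\subsection{A decomposition without doubling}
The decompositions of \cite{HS,MOV,He} use families of sets whose neighbourhoods have controlled measure. For our purposes it is enough to move the mass of $f$ until its density is at most $\lambda$. The construction is in the spirit of the filling scheme of \cite{CO} and of the nondoubling theory of \cite{NTV}.

\begin{lem}\label{lem:CZ}
Let $f\ge0$ be continuous and compactly supported, and let $\lambda>0$ satisfy $\lambda\mu(X)>\|f\|_1$. Then there are an open set $\Omega$ with $\mu(\Omega)\le2\|f\|_1/\lambda$, and finitely many functions $f_i,g_i\ge0$ and radii $r_i>0$, with the following properties up to null sets:
\begin{enumerate}[label=(\roman*)]
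\item $\sum_if_i=(f-2\lambda)_+$ and $\sum_ig_i\le\lambda$;
\item $\|f_i\|_1=\|g_i\|_1$, and $f_i,g_i$ vanish outside a common ball of radius $4r_i$;
\item $B(y,r_i)\subset\Omega$ whenever $f_i(y)>0$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $r>0$ so that $|f(x)-f(y)|<\lambda$ when $\dist(x,y)<r$. For $k=0,1,\dots$ take a finite family $\mathcal U_k$ of balls of radius $2^{k+2}r$, centred in $\supp f$, such that each ball $B(y,2^{k+1}r)$ with $y\in\supp f$ lies in one of them. Stop at a level where the balls contain $\supp f$ and have measure greater than $\|f\|_1/\lambda$. List all the balls as $U_1,U_2,\dots$, in order of increasing level, and set $r_i=2^kr$ if $U_i$ has level $k$.

Let $u_0=(f-2\lambda)_+$ and $w_0=\lambda$. Inductively, let $f_i$ and $g_i$ be the constant multiples of $u_{i-1}\one_{U_i}$ and $w_{i-1}\one_{U_i}$ whose integrals both equal
\[
\min\Big\{\int_{U_i}u_{i-1}\di\mu,\ \int_{U_i}w_{i-1}\di\mu\Big\},
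\]
and set $u_i=u_{i-1}-f_i\ge0$ and $w_i=w_{i-1}-g_i\ge0$. At least one of $u_i$ and $w_i$ vanishes on $U_i$. We say that $U_i$ is \emph{full} if $w_i$ does.

On a full ball $\sum_ig_i=\lambda$, so the union of the full balls has measure at most $\|f\|_1/\lambda$. Let $\Omega$ be the union of this set and $\{f>\lambda\}$. The last ball is too large to be full, so the last $u_i$ is zero. This proves (i), and (ii) is clear.

At level $0$, property (iii) follows from the choice of $r$. Suppose that $U_i$ has level $k\ge1$. Then $f_i$ vanishes on all balls of $\mathcal U_{k-1}$ that are not full. Therefore, if $f_i(y)>0$, a ball of $\mathcal U_{k-1}$ containing $B(y,2^kr)$ must be full.
\end{proof}

\subsection{A weak type criterion}
Let $L$ be a nonnegative self-adjoint operator on $L^2(X)$. Assume that $P_t=e^{-tL}$ has a symmetric kernel $p_t\ge0$ with $\int p_t(x,y)\di\mu(x)=1$ for all $y$. Stein's maximal theorem \cite[Chapter III]{St} states that $f\mapsto\sup_t|P_tf|$ is then bounded on $L^2(X)$. For $f\in L^2(X)$ set
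\[
Vf=|f|+\int_0^\infty|LP_sf|\di s.
\]

\begin{teo}\label{thm:criterion}
Let $\tau\in\{1,\infty\}$. Suppose that, for all $y,z\in X$ and all finite $t\in(0,\tau]$,
\begin{gather}
\int_X\dist(x,y)\,p_t(x,y)\di\mu(x)\lesssim\sqrt t,\label{eq:E}\\
\int_X|p_t(x,y)-p_t(x,z)|\di\mu(x)\lesssim\big(\dist(y,z)/\sqrt t\big)^{1/2}.\label{eq:R}
\end{gather}
If $\tau=1$, suppose also that $L\ge\lambda_0$ for some $\lambda_0>0$. Then the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\|LP_t\|_{1\to1}\lesssim1/\min\{t,\tau\}$ for all $t>0$.
\item Let $T$ be a sublinear operator, bounded on $L^2(X)$, such that $|Tf|\lesssim Vf$ almost everywhere for all $f\in L^2(X)$. Then $T$ satisfies the weak type $(1,1)$ inequality on $L^1(X)\cap L^2(X)$.
\end{enumerate}
\end{teo}
\begin{proof}
(i). Let $s\le t\le\tau$. The kernel of $P_t(I-P_s)$ is
\[
\int_X\big(p_t(x,y)-p_t(x,z)\big)\,p_s(z,y)\di\mu(z).
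\]
So \eqref{eq:R}, \eqref{eq:E} and Jensen's inequality give
\begin{equation}\label{eq:time}
\|P_t(I-P_s)\|_{1\to1}\lesssim\min\{1,s/t\}^{1/4}.
\end{equation}
For $s>t$ this bound is trivial. By the spectral theorem, for a constant $c>0$,
\[
LP_t=c\int_0^\infty\big(P_{t/5}(I-P_s)\big)^5\,\frac{\di s}{s^2}.
\]
Hence $\|LP_t\|_{1\to1}\lesssim\int_0^\infty\min\{1,s/t\}^{5/4}s^{-2}\di s\lesssim1/t$ for $t\le\tau$. The case $t>\tau$ follows by contractivity.

(ii). By sublinearity and density we may assume that $f$ is nonnegative, continuous and compactly supported. We may also assume that $\lambda\mu(X)>\|f\|_1$, as otherwise there is nothing to prove. Apply Lemma \ref{lem:CZ}, set $t_i=r_i^2$, and write $f=g+b$, where
\[
g=\min\{f,2\lambda\}+\sum_iP_{t_i}g_i,\qquad b=\sum_ib_i,\qquad b_i=f_i-P_{t_i}g_i.
\]
Note that $\|b\|_1\le2\|f\|_1$. As in \cite{DM}, we estimate $g$ by duality. For $0\le\phi\in L^2(X)$,
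\[
\sum_i\langle P_{t_i}g_i,\phi\rangle\le\Big\langle\sum_ig_i,\sup_tP_t\phi\Big\rangle\lesssim(\lambda\|f\|_1)^{1/2}\|\phi\|_2.
\]
Thus $\|g\|_2^2\lesssim\lambda\|f\|_1$ and $\mu\{|Tg|>\lambda\}\lesssim\|f\|_1/\lambda$. It remains to prove that $\mu\{Vb>3\lambda\}\lesssim\|f\|_1/\lambda$. In view of the bounds for $\mu(\Omega)$ and $\|b\|_1$, it suffices to show that
\begin{equation}\label{eq:bad}
\int_0^\tau\|\one_{X\setminus\Omega}\,LP_sb_i\|_1\di s\lesssim\|f_i\|_1
\end{equation}
and, if $\tau=1$, that
\begin{equation}\label{eq:tail}
\mu\Big\{\int_1^\infty|LP_sb|\di s>\lambda\Big\}\lesssim\|b\|_1/\lambda.
\end{equation}

Let $t_i\le s\le\tau$, and write $b_i=(f_i-g_i)+(I-P_{t_i})g_i$. By (i), Lemma \ref{lem:CZ}(ii), \eqref{eq:R} and \eqref{eq:time},
\[
\|LP_sb_i\|_1\lesssim s^{-1}\|P_{s/2}b_i\|_1\lesssim s^{-1}(t_i/s)^{1/4}\|f_i\|_1.
\]

Let now $s\le\min\{t_i,\tau\}$. By (i),
\[
\|LP_{s+t_i}g_i\|_1\lesssim\|f_i\|_1/\min\{t_i,\tau\}.
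\]
Set $\Phi(s)=\one_{X\setminus\Omega}P_sf_i$. Lemma \ref{lem:CZ}(iii) and \eqref{eq:E} give $\|\Phi(s)\|_1\lesssim(s/t_i)^{1/2}\|f_i\|_1$, while (i) gives $\|\Phi''(s)\|_1\lesssim s^{-2}\|f_i\|_1$. Taylor's formula on $[s-h,s]$, with $h=\frac s2(s/t_i)^{1/4}$, yields
\[
\|\one_{X\setminus\Omega}\,LP_sf_i\|_1=\|\Phi'(s)\|_1\lesssim s^{-1}(s/t_i)^{1/4}\|f_i\|_1.
\]
Integrating the last three displayed bounds over the respective ranges of $s$ proves \eqref{eq:bad}.

Finally let $\tau=1$ and $\psi=|LP_1b|$, so that $\psi\in L^2(X)$ and $\|\psi\|_1\lesssim\|b\|_1$. The integral in \eqref{eq:tail} is at most $u=\int_0^\infty P_s\psi\di s=L^{-1}\psi$. We use the classical truncation argument of potential theory. Let $\mathcal E$ be the Dirichlet form of $L$, and let $v=\min\{u,\lambda\}$. Both $v$ and $u-v$ are nondecreasing contractions of $u$, so they belong to the domain of $\mathcal E$ and $\mathcal E(u-v,v)\ge0$. Therefore
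\[
\lambda_0\lambda^2\mu\{u>\lambda\}\le\lambda_0\|v\|_2^2\le\mathcal E(v,v)\le\mathcal E(u,v)=\langle\psi,v\rangle\le\lambda\|\psi\|_1,
\]
which gives \eqref{eq:tail}.
\end{proof}

\section{The sub-Laplacian and its heat kernel}\label{s:heat}

\subsection{The heat semigroup}
We return to a connected Lie group $G$, and refer to \cite{VSC} for the following facts. We have
\[
e^{-t\Delta}f(x)=\int_Gf(xy)\di\nu_t(y),\qquad\nu_t=h_t\mu,
\]
where $h_t$ is smooth and strictly positive. The $\nu_t$ form a convolution semigroup of probability measures, invariant under inversion. The Brownian motion $B_t$ on $G$ starts at $e_G$ and has independent increments $B_s^{-1}B_t$ with law $\nu_{t-s}$. Its image in a quotient group is the Brownian motion of that quotient. In particular, if $\chi:G\to\RR$ is a nonzero continuous homomorphism, then $\chi(B_t)$ is a centred Gaussian variable with variance $ct$, where $c>0$.

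Set $D_t(y)=\|\delta_y*\nu_t-\nu_t\|$. This quantity is at most $2$ and is nonincreasing in $t$. By inversion and \eqref{eq:translation},
\begin{equation}\label{eq:D}
D_t(y)=\|h_t(\cdot\,y)-h_t\|_1\le|y|\,\|\nabla h_t\|_1.
\end{equation}
For $L=\Delta$, the left-hand sides of \eqref{eq:E} and \eqref{eq:R} are $\EE|B_t|$ and $D_t(z^{-1}y)$.

We use two known consequences of Gaussian bounds. On every $G$, for each $b\ge0$,
\begin{equation}\label{eq:local}
\int_Ge^{b|x|/\sqrt t}\big(h_t+\sqrt t\,|\nabla h_t|\big)(x)\di\mu(x)\le C_b\qquad\forall t\in(0,1]
\end{equation}
(see \cite{VSC,tER}). If $G$ has polynomial growth, then
\begin{equation}\label{eq:polygrowth}
\EE|B_t|\lesssim t^{1/2},\qquad\|\nabla h_t\|_1\lesssim t^{-1/2}\qquad\forall t>0
\end{equation}
(see \cite{SC} or \cite[Chapter VIII]{VSC}).

The first of these estimates is known to hold on all amenable Lie groups (see \cite[\S1]{Du} and its references). We include a short proof.

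\begin{prop}\label{prp:escape}
If $G$ is amenable, then $\EE|B_t|\lesssim\sqrt t$ for all $t>0$.
\end{prop}
\begin{proof}
We may assume that $G$ is simply connected. By \eqref{eq:local}, it suffices to prove that $\EE\max_{k\le n}|B_k|\lesssim\sqrt n$, where $k$ and $n\ge1$ are integers. We argue by induction on $\dim G$.

If $G$ has polynomial growth, then by \eqref{eq:polygrowth} we have $\PP(|B_k|>s)\le1/2$ for $k\le n$ and $s\ge C\sqrt n$. For such $s$, Ottaviani's inequality gives $\PP(\max_{k\le n}|B_k|>2s)\le2\,\PP(|B_n|>s)$, and we integrate in $s$.

Otherwise, let $\lie m$ be as in Section \ref{subs:ideal}, and let $\bar B_k$ be the image of $B_k$ in $G/\exp\lie m$. Write $B_k=\exp(v_k)\gamma_k$ with $v_k\in\lie m$ and $|\gamma_k|=|\bar B_k|$, and let $\xi_k=B_{k-1}^{-1}B_k$. Then $v_0=0$, and $\exp(v_k-v_{k-1})=\gamma_{k-1}\xi_k\gamma_k^{-1}$ has length at most
\[
\rho=2\max_{k\le n}|\bar B_k|+\max_{k\le n}|\xi_k|.
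\]
By Lemma \ref{lem:distortion}, $\|v_k\|\le ne^{C(1+\rho)}$ for $k\le n$, and then $|B_k|\lesssim1+\rho+\log n$. Finally $\EE\rho\lesssim\sqrt n$, by the inductive hypothesis and the bound $\EE\max_{k\le n}|\xi_k|^2\le n\,\EE|B_1|^2$.
\end{proof}

\subsection{Translations along an abelian ideal}\label{subs:ideal-translations}
In this subsection $G$, $\lie m$, $\lie z$, $\chi$ and $\beta$ are as in Section \ref{subs:ideal}. We first represent the heat kernel by superposition of measures that are spread out along cosets of $\exp\lie m$.

Let $U_0,U_1,\dots$ be independent and uniformly distributed in the unit ball of $\lie m$, and let $\sigma$ be the law of $\exp U_0$. The measure $\sigma*\beta$ has a bounded, compactly supported density. Since $h_1>0$, there exists $c_0\in(0,1)$ such that
\begin{equation}\label{eq:minor}
\nu_1\ge c_0\,\sigma*\beta.
\end{equation}
Given a sequence $\mathbf x=(x_0,\dots,x_n)$ in $G$ with $x_0=e_G$, and a set $S\subset\{0,\dots,n-1\}$, let $\theta_{\mathbf x,S}$ be the law of
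\begin{equation}\label{eq:product}
\prod_{j=0}^{n-1}\Big(\exp\big(\one_S(j)U_j\big)\,x_j^{-1}x_{j+1}\Big)=\exp\Big(\sum_{j\in S}x_j\cdot U_j\Big)\,x_n,
\end{equation}
where the factors are ordered from left to right. Replacing $U_j$ by $U_j+v_j$ changes its law by $O(\|v_j\|)$ in total variation. Hence, with a constant independent of $\mathbf x$ and $S$,
\begin{equation}\label{eq:shift}
\|\delta_{\exp v}*\theta_{\mathbf x,S}-\theta_{\mathbf x,S}\|\lesssim\sum_{j\in S}\|v_j\|\qquad\text{whenever }v=\sum_{j\in S}x_j\cdot v_j,\quad v_j\in\lie m.
\end{equation}

When $\lie z=0$, one large value of $\chi(x_j)$ makes the right-hand side small. Vectors of $\lie z$ cannot be treated in this way, because of \eqref{eq:polynomial}. We obtain them by combining the contributions of many oscillations of $\chi$.

\begin{lem}\label{lem:oscillation}
Suppose that $\lie z\ne0$. There exist a positive integer $J$ and $\varepsilon\in(0,1)$ with the following property. For all sufficiently large $R$, there is a probability measure $\theta_R$ such that $\nu_{2J(R^2+1)}\ge\varepsilon\,\theta_R$ and
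\[
\|\delta_{\exp v}*\theta_R-\theta_R\|\lesssim e^{-R}\|v\|\qquad\forall v\in\lie z.
\]
\end{lem}
\begin{proof}
The integer $J$ is chosen at the end, and $R$ is large depending on $J$. For $1\le j\le2J$ take independent random elements $\eta_j$ with law $\beta$ and $\xi_j$ with law $\nu_{R^2}$. Set $x_j=\eta_1\xi_1\cdots\eta_j\xi_j$ and $S=\{0,\dots,2J-1\}$. By \eqref{eq:minor} and \eqref{eq:product},
\begin{equation}\label{eq:lower}
\nu_{2J(R^2+1)}\ge c_0^{2J}\,\EE\,\theta_{\mathbf x,S}.
\end{equation}

\emph{Step 1: an event on which $\chi$ oscillates.} Let $E$ be the event that, for all $j$,
\[
|\xi_j|\le KR\qquad\text{and}\qquad\chi(\xi_1\cdots\xi_j)\in\begin{cases}[2R,3R]&\text{if $j$ is odd,}\\ [-R,0]&\text{if $j$ is even.}\end{cases}
\]
The Gaussian law of $\chi(\xi_j)/R$ does not depend on $R$. It gives mass at least $2p$, for some $p>0$, to each interval of length $1$ in $[-4,4]$. By Proposition \ref{prp:escape} we can choose $K$ so that $\PP(|\xi_j|>KR)\le p$. Successive conditioning gives $\PP(E)\ge p^{2J}$. The constants $K$ and $p$ are independent of $J$ and $R$.

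\emph{Step 2: upper bounds on $E$.} On $E$ we have $|x_j|\le2J(1+KR)$. So, by \eqref{eq:polynomial} and the definition of $E$, for $R$ large and $0\le i,j\le2J$,
\begin{equation}\label{eq:slow}
\|\Ad(x_j)^{\pm1}|_{\lie z}\|\le e^{R/4},\qquad|\chi(x_i^{-1}x_j)|\le5R.
\end{equation}
Let $A_i=\Ad(\eta_i\xi_i)|_{\lie m}$. Then $\|A_i\|\le e^{C_0(1+KR)}$ by \eqref{eq:exponential}. Since $\lie z$ is invariant, $A_i\Pi-\Pi A_i=(I-\Pi)A_i\Pi$. Telescoping gives
\begin{multline*}
A_1\cdots A_j=A_1\cdots A_j(I-\Pi)+\Pi A_1\cdots A_j\\
+\sum_{i=1}^jA_1\cdots A_{i-1}(I-\Pi)\,A_i\,\Pi A_{i+1}\cdots A_j.
\end{multline*}
By \eqref{eq:slow} and \eqref{eq:conformal}, $\|A_1\cdots A_i(I-\Pi)\|\le e^{R/4}$ and $\|\Pi A_{i+1}\cdots A_j\|\le e^{5R}$. Consequently, for $R$ large,
\begin{equation}\label{eq:upper}
\|\Ad(x_j)|_{\lie m}\|\le e^{K'R},\qquad K'=C_0K+6.
\end{equation}
It is essential that $K'$ does not depend on $J$.

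\emph{Step 3: a lower bound for all functionals.} For $\ell\in\lie m^*$ write $\ell_j=\ell\circ\Ad(x_j)|_{\lie m}$. Fix values of the $\xi_j$ for which $E$ holds. We claim that, with probability at least $1/2$ in the $\eta_j$,
\begin{equation}\label{eq:good}
\max_{j\in S}\|\ell_j\|\ge e^R\,\|\ell|_{\lie z}\|\qquad\forall\ell\in\lie m^*.
\end{equation}

The set $\Lambda=\{\ell:\|\ell|_{\lie z}\|=1,\ \|\ell\|\le e^R\}$ has an $e^{-K'R}$-dense subset $\Lambda'$ with at most $3^de^{d(K'+1)R}$ elements. If \eqref{eq:good} fails, then it fails for some $\ell\in\Lambda$, because $\ell_0=\ell$. By \eqref{eq:upper}, some $\ell\in\Lambda'$ then satisfies $\|\ell_j\|\le2e^R$ for all $j\in S$.

Fix $\ell\in\Lambda'$ and an odd $j\in S$, and condition on $\eta_1,\dots,\eta_{j-1}$. By \eqref{eq:slow}, $\|\ell_{j-1}\|\ge e^{-R/4}$. Let $w=\xi_j\cdot w_0$, where $w_0$ is a unit vector of $\lie m_1$. Then $\|\Pi w\|=e^{\chi(\xi_j)}\ge e^{2R}$. So the inequality $\|\ell_j\|\le2e^R$ implies that
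\[
|\ell_{j-1}(\eta_j\cdot w)|\le2e^{-3R/4}\,\|\ell_{j-1}\|\,\|\Pi w\|.
\]
By Lemma \ref{lem:sublevel}, this has conditional probability at most $e^{-\kappa R/2}$ for $R$ large. There are $J$ odd indices in $S$. Hence \eqref{eq:good} fails with probability at most
\[
3^d\exp\big(d(K'+1)R-\kappa JR/2\big).
\]
The claim follows if we take $J>2d(K'+1)/\kappa$ and then $R$ large.

\emph{Step 4: conclusion.} The norm $v\mapsto\min\{\sum_{j\in S}\|v_j\|:v=\sum_{j\in S}x_j\cdot v_j\}$ on $\lie m$ has dual norm $\ell\mapsto\max_{j\in S}\|\ell_j\|$. So, if \eqref{eq:good} holds, its value at $v\in\lie z$ is at most $e^{-R}\|v\|$. Let $\theta_R$ be the expectation of $\theta_{\mathbf x,S}$ conditional on \eqref{eq:good}, an event of probability at least $p^{2J}/2$. The lemma follows from \eqref{eq:shift} and \eqref{eq:lower}, with $\varepsilon=(c_0p)^{2J}/2$.
\end{proof}

Define the nonzero abelian ideal $\lie v$ by $\lie v=\lie z$ if $\lie z\ne0$, and $\lie v=\lie m$ if $\lie z=0$.

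\begin{prop}\label{prp:ideal}
For all $y\in\exp\lie v$ and $t>0$,
\[
D_t(y)\lesssim(1+|y|)/\sqrt t.
\]
\end{prop}
\begin{proof}
Write $y=\exp v$ and $r=\log(3+\|v\|)\ge1$. By Lemma \ref{lem:distortion}, we must show that $D_t(y)\lesssim r/\sqrt t$. We may assume that $\sqrt t/r$ is large.

\emph{Case $\lie z=0$.} By monotonicity we may take $t=n\in\NN$. Using \eqref{eq:minor}, write $\nu_1=c_0\,\sigma*\beta+(1-c_0)\nu'$ with $\nu'$ a probability measure. Mark each index $j\ge0$ independently with probability $c_0$. Given the marks, choose independent $\gamma_j\in G$, with law $\beta$ if $j$ is marked and $\nu'$ if not. Let $x_j=\gamma_0\cdots\gamma_{j-1}$, and let $S$ be the set of marked indices less than $n$. Then $\nu_n=\EE\,\theta_{\mathbf x,S}$. Set $H=\max_{j\in S}\chi(x_j)$, with $H=-\infty$ if $S$ is empty. Since $\|x_j^{-1}\cdot v\|=e^{-\chi(x_j)}\|v\|$, \eqref{eq:shift} gives
\begin{equation}\label{eq:height}
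D_n(y)\lesssim\EE\min\{1,e^{r-H}\}=\int_0^\infty e^{-s}\,\PP(H\le r+s)\di s.
\end{equation}

As $\chi$ vanishes on $\exp\lie m$, each $\chi(\gamma_j)$ has the law of $\chi(B_1)$. Let $j_1<j_2<\cdots$ be the marked indices and $Z_i=\chi(x_{j_i+1})$. Then $|Z_i-\chi(x_{j_i})|\le C$. The random walk $Z_i$ has independent, identically distributed steps, and by Wald's identities they are centred with finite positive variance. For such a walk the gambler's ruin estimate \cite[\S5.1]{LL} states that
\[
\PP\Big(\max_{i\le k}Z_i\le u\Big)\lesssim(1+u)\,k^{-1/2}\qquad\forall u\ge0,\ k\ge1.
\]
Moreover $\PP(\#S<c_0n/2)\lesssim1/n$ by Chebyshev's inequality. Thus $\PP(H\le u)\lesssim(1+u)/\sqrt n$ for $u\ge0$, and \eqref{eq:height} yields $D_n(y)\lesssim r/\sqrt n$.

\emph{Case $\lie z\ne0$.} Let $R=(r\sqrt t)^{1/2}$. Then $R$ is large and $R\ge\max\{2r,t^{1/4}\}$. In the notation of Lemma \ref{lem:oscillation}, set $T=2J(R^2+1)$ and $n=\lfloor t/T\rfloor\sim\sqrt t/r$. Write $\nu_T=\varepsilon\theta_R+\theta'$, where $\theta'\ge0$ has mass $1-\varepsilon$. Then
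\[
\nu_{nT}=(\theta')^{*n}+\varepsilon\sum_{i=0}^{n-1}(\theta')^{*i}*\theta_R*\nu_{(n-1-i)T},\qquad(\theta')^{*i}\le\nu_{iT}.
\]
For $x\in G$ we have $yx=x\exp(x^{-1}\cdot v)$. So Lemma \ref{lem:oscillation} and \eqref{eq:polynomial} give
\[
\|(\delta_{yx}-\delta_x)*\theta_R\|\lesssim\min\{1,e^{r-R}(1+|x|)^d\}\le e^{-R/(2d)}(1+|x|).
\]
We integrate this against $(\theta')^{*i}$ and use Proposition \ref{prp:escape}. The result is
\[
D_t(y)\le D_{nT}(y)\lesssim(1-\varepsilon)^n+n\sqrt t\,\exp\big(-t^{1/4}/(2d)\big)\lesssim r/\sqrt t.\qedhere
\]
\end{proof}

\subsection{$L^1$-regularity of the heat kernel}
To handle arbitrary translations, we match mass in a quotient group at a geometric sequence of times, as in the maximal coupling of \cite{Gr}. Proposition \ref{prp:ideal} then applies to the matched mass.

\begin{prop}\label{prp:regularity}
Suppose that $G$ is amenable. For all $y\in G$, $r\ge\max\{1,|y|\}$ and $t>0$,
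\[
D_t(y)\lesssim\frac r{\sqrt t}\,\log^{\dim G}\Big(2+\frac{\sqrt t}r\Big).
\]
\end{prop}
\begin{proof}
An element of $G$ has a lift of the same length to the universal cover, and projection does not increase total variation. So we may assume that $G$ is simply connected. We argue by induction on $\dim G$. For groups of polynomial growth the estimate follows from \eqref{eq:D} and \eqref{eq:polygrowth}. Otherwise let $\bar G=G/\exp\lie v$, and denote by a bar the image in $\bar G$ of a point or a measure.

We may assume that $t\ge8r^2$. Set $t_0=0$ and $t_k=4^kr^2$ for $k\ge1$. Let $n$ be the largest integer with $t_n\le t/2$, so that $n\ge1$ and $2^n\sim\sqrt t/r$. Starting from $\alpha_0^+=\delta_y$ and $\alpha_0^-=\delta_{e_G}$, we define nonnegative measures such that, for $1\le k\le n$,
\begin{equation}\label{eq:split}
\alpha_{k-1}^\pm*\nu_{t_k-t_{k-1}}=\alpha_k^\pm+\omega_k^\pm,\qquad\bar\omega_k^+=\bar\omega_k^-,\qquad\bar\alpha_k^+\perp\bar\alpha_k^-.
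\end{equation}
Namely, if $\zeta^\pm$ are the measures on the left, then $\omega_k^\pm$ is $\zeta^\pm$ multiplied by the lift to $G$ of the density of $\min\{\bar\zeta^+,\bar\zeta^-\}$ with respect to $\bar\zeta^\pm$.

By \eqref{eq:split}, $\bar\alpha_k^+-\bar\alpha_k^-=\delta_{\bar y}*\bar\nu_{t_k}-\bar\nu_{t_k}$, and for $k\ge1$ this is the Jordan decomposition. So the inductive hypothesis gives
\begin{equation}\label{eq:mass}
a_k:=\|\alpha_k^+\|+\|\alpha_k^-\|\lesssim2^{-k}(1+k)^{\dim\bar G}\qquad(0\le k\le n).
\end{equation}
Moreover
\[
\delta_y*\nu_t-\nu_t=(\alpha_n^+-\alpha_n^-)*\nu_{t-t_n}+\sum_{k=1}^n(\omega_k^+-\omega_k^-)*\nu_{t-t_k}.
\]
Since $\bar\omega_k^+=\bar\omega_k^-$, disintegration over $\bar G$ shows that $\omega_k^+$ and $\omega_k^-$ are the marginals of a nonnegative measure on the set of pairs $(x,x')$ with $x^{-1}x'\in\exp\lie v$. For such a pair, by Proposition \ref{prp:ideal},
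\[
\|(\delta_x-\delta_{x'})*\nu_{t-t_k}\|\le D_{t/2}(x^{-1}x')\lesssim(1+|x|+|x'|)/\sqrt t.
\]
Writing $I(\alpha)=\int(1+|x|)\di\alpha(x)$, we conclude that
\begin{equation}\label{eq:reduced}
D_t(y)\lesssim a_n+t^{-1/2}\sum_{k=1}^n\big(I(\omega_k^+)+I(\omega_k^-)\big).
\end{equation}

Now \eqref{eq:split}, the triangle inequality and Proposition \ref{prp:escape} give
\[
I(\omega_k^\pm)\le I(\alpha_{k-1}^\pm)-I(\alpha_k^\pm)+C2^kr\,a_{k-1}.
\]
These bounds telescope. By \eqref{eq:mass}, the sum in \eqref{eq:reduced} is therefore $O(r\,n^{\dim\bar G+1})$. Since $\dim\bar G+1\le\dim G$ and $n\sim\log(2+\sqrt t/r)$, the induction is complete.
\end{proof}

\subsection{A logarithmic lower bound}
In this subsection $G=\RR^2\rtimes\RR^2$, with product
\[
(x,y,u,v)(x',y',u',v')=\big(x+e^ux',\ y+e^u(y'+vx'),\ u+u',\ v+v'\big),
\]
and $\Delta$ is defined by the basis $\partial_u$, $\partial_v$, $e^u(\partial_x+v\partial_y)$, $e^u\partial_y$ of left-invariant vector fields. The idea of the example is that the ratio $y/x$ retains the value that $v$ had when $u$ was largest.

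\begin{prop}\label{prp:example}
On this group, $\|\nabla h_t\|_1\gtrsim t^{-1/2}\log t$ for all large $t$.
\end{prop}
\begin{proof}
Let $u,v,W,W'$ be independent real Brownian motions with variance $2t$ at time $t$. Then $B_t=(x_t,y_t,u_t,v_t)$, where
\[
x_t=\int_0^te^{u_s}\di W_s,\qquad y_t=\int_0^tv_s\di x_s+\int_0^te^{u_s}\di W'_s.
\]
Integration by parts gives $\int_0^tv_s\di x_s=\int_0^t(x_t-x_s)\di v_s$. Hence, given $u$ and $W$, the ratio $z_t=y_t/x_t$ is a centred Gaussian variable with variance
\[
\Sigma^2=\frac2{x_t^2}\Big(A+\int_0^t(x_t-x_s)^2\di s\Big),\qquad A=\int_0^te^{2u_s}\di s.
\]
Left translation by $g=(0,0,0,1)$ adds $1$ to $y/x$, and $|g|\le1$. So, by \eqref{eq:D},
\begin{equation}\label{eq:ratio}
\begin{split}
\|\nabla h_t\|_1\ge D_t(g)&\ge\PP(-1<z_t\le0)\\
&\gtrsim\EE\min\{1,\Sigma^{-1}\}=\int_1^\infty\PP(\Sigma\le s)\,\frac{\di s}{s^2}.
\end{split}
\end{equation}

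Let $t^{1/4}\le r\le t^{1/2}$. Consider the event that $u_s\ge0$ for at least half of the times $s\in[0,r^2]$, that $u_{r^2}\le-2r$, and that $u_s-u_{r^2}\le r$ for all $s\in[r^2,t]$. By scaling and the reflection principle, its probability is at least $cr/\sqrt t$. On this event $A\ge r^2/2$ and, for $t$ large,
\[
\EE\Big[\int_0^t(x_t-x_s)^2\di s\,\Big|\,u\Big]=2\int_0^tse^{2u_s}\di s\le2r^2A+t^2e^{-2r}\le3r^2A.
\]
Thus $\int_0^t(x_t-x_s)^2\di s\le12r^2A$ with conditional probability at least $3/4$. Given $u$, the variable $x_t$ is centred Gaussian with variance $2A$, so $x_t^2\ge A/2$ with conditional probability at least $1/2$. When both inequalities hold, $\Sigma\le8r$. Therefore $\PP(\Sigma\le8r)\gtrsim r/\sqrt t$ for $t^{1/4}\le r\le t^{1/2}$, and the conclusion follows from \eqref{eq:ratio}.
\end{proof}

\section{The weak type theorem}\label{s:theorem}

We now assemble the results of the previous sections.

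\begin{proof}[Proof of Theorem \ref{thm:heat}]
For $t\le2$, \eqref{eq:gradient} follows from \eqref{eq:local} and the semigroup property. Since $\int X_jh_1\di\mu=0$, we have
\[
X_jh_{t+1}(x)=\int_G\big(h_t(xy^{-1})-h_t(x)\big)\,X_jh_1(y)\di\mu(y).
\]
So, for $t\ge1$, Proposition \ref{prp:regularity} with $r=1+|y|$ gives
\[
\|X_jh_{t+1}\|_1\lesssim t^{-1/2}\log^{\dim G}(2+t)\int_G(1+|y|)\,|X_jh_1(y)|\di\mu(y).
\]
The integral is finite by \eqref{eq:local}, and \eqref{eq:gradient} is proved. The estimate \eqref{eq:modulus} is Proposition \ref{prp:regularity} if $|y|\ge1$, and follows from \eqref{eq:D} and \eqref{eq:gradient} if $|y|\le1$.

Since $D_t\le2$, \eqref{eq:modulus} implies \eqref{eq:R} for all $t>0$. Proposition \ref{prp:escape} gives \eqref{eq:E}. So the hypotheses of Theorem \ref{thm:criterion} hold with $\tau=\infty$, and part (i) of that theorem is \eqref{eq:analytic}. The last assertion is Proposition \ref{prp:example}.
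\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $G$ is amenable, we have just seen that Theorem \ref{thm:criterion} applies with $\tau=\infty$. If $G$ is not amenable, then $\Delta\ge\lambda_0>0$. Indeed, otherwise there would be $f_n\in C_c^\infty(G)$ with $\|f_n\|_2=1$ and $\|\nabla f_n\|_2\to0$. By \eqref{eq:translation} these would be almost invariant vectors for the regular representation, whose existence implies amenability. Moreover \eqref{eq:E} and \eqref{eq:R} hold for $t\le1$, by \eqref{eq:local} and \eqref{eq:D}. So Theorem \ref{thm:criterion} applies with $\tau=1$.

The operators in question are bounded on $L^2(G)$, by Stein's maximal theorem or by the spectral theorem. It remains to compare them with $V$. The inequalities $\mathcal Mf\le Vf$ and $|F(\Delta)f|\le\|a\|_\infty Vf$ are immediate. Finally,
\[
t\sqrt\lambda\,e^{-t\sqrt\lambda}=\int_0^\infty\frac t{\sqrt{\pi s}}\,e^{-t^2/(4s)}\,\lambda e^{-s\lambda}\di s,
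\]
and the norm of $t\mapsto ts^{-1/2}e^{-t^2/(4s)}$ in $L^2(\mathrm dt/t)$ is finite and independent of $s$. Hence $\mathcal Gf\lesssim Vf$ by Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:homogeneous}]
Write the manifold as $G/K$, with $G$ a connected Lie group of isometries and $K$ compact. There is a left-invariant, right-$K$-invariant metric on $G$ for which $G\to G/K$ is a Riemannian submersion with totally geodesic fibres of constant volume. The heat semigroup of $G/K$ is the restriction of that of $G$ to right-$K$-invariant functions. So it suffices to treat $G$.

Let $X_1,\dots,X_q$ be an orthonormal basis of $\lie g$. The Riemannian measure is a multiple of $m\mu$, where $m$ is a positive character of $G$. With $c_j=X_jm(e_G)$, the Laplace--Beltrami operator is
\[
L=\Delta-\sum_jc_jX_j=m^{-1/2}(\Delta+\lambda_0)\,m^{1/2},\qquad\lambda_0=\frac14\sum_jc_j^2.
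\]
If $\lambda_0=0$, then $m=1$ and Theorem \ref{thm:main} applies. Otherwise $L\ge\lambda_0>0$ on $L^2(m\mu)$, and $e^{-tL}f(x)=\int f(xy)\di\nu'_t(y)$, where $\nu'_t=e^{-\lambda_0t}m^{1/2}\nu_t$ is a probability measure. Since $m^{\pm1}(x)\le e^{C|x|}$, from \eqref{eq:local} and \eqref{eq:translation} we obtain, for $t\le1$,
\[
\int_G|y|\di\nu'_t(y)\lesssim\sqrt t,\qquad\|\delta_y*\nu'_t-\nu'_t\|\le|y|\,\|\nabla(m^{-1/2}h_t)\|_1\lesssim\frac{|y|}{\sqrt t}.
\]
Thus Theorem \ref{thm:criterion} applies to $L$ with $\tau=1$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ergodic}]
Denote the averages by $A_t\phi$. We use Calder\'on's transference argument. Given a compact set $K\subset G$, let $M_K\phi(y)=\sup_t\int_K|\phi(yx)|\di\nu_t(x)$. By amenability there is a compact set $E$ of positive measure with $\mu(EK)\le2\mu(E)$. Set $f_y(x)=|\phi(yx)|\one_{EK}(x)$. Then $M_K\phi(yx)\le\mathcal Mf_y(x)$ for $x\in E$. We apply Theorem \ref{thm:main} to $f_y$ and integrate over $Y$. This shows that $\{M_K\phi>\lambda\}$ has measure $O(\|\phi\|_1/\lambda)$, uniformly in $K$. Hence $\phi\mapsto\sup_t|A_t\phi|$ is of weak type $(1,1)$, and it is enough to prove convergence on a dense subspace.

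The $A_t$ form a strongly continuous semigroup of self-adjoint contractions on $L^2(Y)$. Since $h_t>0$, its fixed vectors are the $G$-invariant functions. These, together with the functions whose spectral measure for the generator is supported away from $0$, span a dense subspace of $L^2(Y)$, hence of $L^1(Y)$. For a function $\phi$ of the second kind, $\int_1^\infty\|\partial_tA_t\phi\|_2\di t<\infty$ and $\|A_t\phi\|_2\to0$. Therefore $A_t\phi\to0$ almost everywhere.
\end{proof}

\end{document}
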